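\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bP}{\mathbf{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Random Cayley graphs for products of simple groups]
{Expansion of random Cayley graphs\\ for products of finite simple groups}
\author{Claude}
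\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a direct product of finite simple groups of Lie type of rank at most $r$, with no restriction on the number of factors or on their repetition. We prove that, if $G$ can be generated by $d$ elements, then $C(r)\,d$ random elements of $G$ give with high probability an expander Cayley graph, with spectral gap bounded below in terms of $r$ and $d$. The number of random elements is optimal up to the factor $C(r)$. The proof rests on an exponential estimate for random words that may be much longer than the orders of the simple factors.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Cayley graphs of finite groups are among the main sources of expanders, and it is natural to ask how many random elements of a given group are needed to produce one. Alon and Roichman \cite{AR} proved in 1994 that $O(\log|G|)$ elements suffice for every finite group $G$. This is sharp for abelian groups. For groups that are far from abelian, one expects a bounded number.

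In 2008, Bourgain and Gamburd \cite{BG} confirmed this expectation for $\mathrm{SL}_2(\mathbb{F}_p)$. Breuillard, Green, Guralnick and Tao \cite{BGGT} then showed that random pairs expand in all finite simple groups of Lie type of bounded rank, and they also treated products of a \emph{bounded} number of such groups \cite[Theorem 8.3]{BGGT}. Uniformity in the generating set has since been studied by Becker and Breuillard \cite{BB}. Products with a growing number of factors occur in the work of Bourgain, Gamburd and Sarnak \cite{BGS} and of Varj\'u \cite{V}. There the generators are reductions of fixed matrices and each factor is repeated only boundedly often.

A boundedly generated product can be far larger than these. By the work of Hall \cite{H}, the power $S^M$ of a non-abelian simple group remains boundedly generated when $M$ is as large as a fixed power of $|S|$. Random generation of such powers was considered by Kantor and Lubotzky \cite{KL}. Expanding generating sets for high powers of special linear groups come from Kassabov's work on universal lattices \cite{K}, and Lubotzky and Shomroni \cite{LS} have recently constructed them for powers of simple groups of Lie type. These generating sets are specially designed. To our knowledge it has remained open whether boundedly many \emph{random} elements expand in such groups, even in $\mathrm{PSL}_2(\mathbb{F}_q)^{q^{2}}$.

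In this paper we answer this question for all products of groups of bounded rank. We need some notation. For a finite or compact group $G$, a tuple $\theta=(\theta_1,\dots,\theta_k)\in G^k$ and a unitary representation $\pi$ of $G$, put
\[
\Delta_\theta=\sum_{i=1}^k\Big(1-\frac{\pi(\theta_i)+\pi(\theta_i)^{-1}}{2}\Big),
\quad\text{so that}\quad
\langle\Delta_\theta v,v\rangle=\frac12\sum_{i=1}^k\|\pi(\theta_i)v-v\|^2 .
\]
We write $\gap(\theta)$ for the infimum of the eigenvalues of $k^{-1}\Delta_\theta$ in the non-trivial irreducible representations. For finite $G$ this is the normalized spectral gap of the Cayley graph. Let $\cS(r)$ be the class of non-abelian finite simple groups of Lie type, twisted or not, of rank at most $r$. For a direct product $G$ of such groups, let $s(G)\ge 60$ be the least order of a factor.

\begin{theorem}\label{main}
For every $r$ there is an integer $C=C(r)$, and for every $r$ and $d$ there is $\varepsilon=\varepsilon(r,d)>0$, with the following property. Let $G$ be a finite direct product of groups in $\cS(r)$ that can be generated by $d$ elements. If $\theta$ is uniformly distributed in $G^{Cd}$, then
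\[
\Prob\big(\gap(\theta)\ge\varepsilon\big)\ge 1-s(G)^{-2}.
\]
\end{theorem}

We may take for $d$ the minimal number of generators of $G$. No shorter tuple has a positive gap, so the number $Cd$ is optimal up to the value of $C$. In particular, in a family of products of groups in $\cS(r)$, boundedly many random elements give expanders if and only if the family is boundedly generated. We do not claim that $\varepsilon$ is independent of $d$, and we prove nothing about factors of unbounded rank.

The estimate does not involve the number of factors, so it passes to infinite products.

\begin{corollary}\label{cor}
Let $G$ be an infinite Cartesian product of groups in $\cS(r)$ that is topologically generated by $d$ elements, and let $\theta\in G^{Cd}$ be Haar distributed. Then $\gap(\theta)\ge\varepsilon$ with probability at least $1-s(G)^{-2}$. Almost surely, the gap is at least $\varepsilon$ after finitely many factors are deleted.
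\end{corollary}

The difficulty in Theorem \ref{main} lies in the length of the words involved. Detecting a gap through return probabilities requires words of length at least of order $\log|G|$. The usual way to show that a word seldom vanishes on a group $S$ defined over $\mathbb{F}_q$ is to count the zeros of a polynomial \cite{GHSSV,BGGT}, and this requires the length to be smaller than $q$. For $G=S^M$ the length $\log|G|$ can be a large power of $|S|$, and $S$ satisfies laws of much smaller length. We therefore count zeros in one variable at a time. A trace inequality allows us to replace a random word by a word in which one letter occurs only rarely. Each use of this device costs boundedly many letters and multiplies the admissible length by a fixed power of $|S|$.

\subsection{Plan of the proof}
Section \ref{sec:pre} collects the facts that we quote and introduces random words. In Section \ref{sec:eig} we show that a weak bound for random words becomes a strong bound for the number of small eigenvalues once a few random generators are added. The reason is that random translates of a small subspace of an irreducible representation are almost orthogonal. In Section \ref{sec:red} we state an estimate on long words, Theorem \ref{words}, and deduce the main theorem from it.

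Sections \ref{sec:alg}--\ref{sec:step} prove Theorem \ref{words}. Section \ref{sec:alg} contains the algebraic input, which concerns words with constants in one variable. In Section \ref{sec:ind} we set up an induction on the number of letters by dividing a measure on tuples into a diffuse part and a concentrated part. The diffuse part, treated in Section \ref{sec:step}, is where the gain in length occurs.

\section{Simple groups and random words}\label{sec:pre}

\subsection{Facts on groups of Lie type}
The rank bound $r$ is fixed from now on. Throughout, $S$ is a group in $\cS(r)$, $s=|S|$, and $\lambda$ is the uniform probability measure on $S$. There are constants $0<c_0<1$, $n_0$ and $s_0$, depending only on $r$, such that the following hold when $s\ge s_0$.
\begin{itemize}
\item[(F1)] A uniformly random pair in $S$ has gap at least $c_0$ with probability at least $1-s^{-c_0}$.
\item[(F2)] $|\chi(g)|\le s^{-c_0}\chi(1)$ for every non-trivial irreducible character $\chi$ of $S$ and every $g\ne1$.
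\item[(F3)] For the algebraic closure $K$ of the defining field and some $2\le n\le n_0$, the group $S$ embeds in $\mathrm{PGL}_n(K)$ without preserving any proper non-zero subspace of $K^n$. Moreover $S$ has an element whose order is at least $s^{c_0}$ and prime to the characteristic of $K$.
\end{itemize}
Here (F1) is \cite[Theorem 1.2]{BGGT}, and (F2) is Gluck's bound $O(q^{-1/2})$ for character ratios \cite{G1,G2}. For (F3), take a non-trivial composition factor of a faithful module of bounded dimension for the corresponding quasisimple group, and an element of maximal order in the diagonal subgroup \cite{Ca}.

It follows from (F2) that
\begin{equation}\label{index}
[S:H]\ge s^{c_0}\quad\text{for every proper subgroup } H\subset S .
\end{equation}
Indeed, some element has no fixed point on $S/H$, and evaluating the permutation character at it gives $1\le s^{-c_0}([S:H]-1)$.

We also use that every $S\in\cS(r)$ is generated by two elements \cite{St}, and that there are at most two finite simple groups of any given order \cite{KLST}.

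\subsection{Return probabilities}
Let $F_k$ be the free group on $k$ letters. Let $X_t$ be the random walk on $F_k$ in continuous time that starts at $1$ and multiplies by each letter, and by each inverse of a letter, at rate $1/2$. We write $w(\theta)$ for the value of a word $w$ at $\theta\in G^k$. In any unitary representation,
\[
e^{-t\Delta_\theta}=\E\,\pi(X_t(\theta)).
\]
For finite $G$, the regular representation gives
\[
R_t(\theta):=\Prob(X_t(\theta)=1)=|G|^{-1}\tr e^{-t\Delta_\theta}.
\]
The matrix $e^{-t\Delta_\theta}$ is positive definite with constant diagonal, so
\begin{equation}\label{sup}
\Prob(X_t(\theta)=g)\le R_t(\theta)\quad\text{for all } g\in G.
\end{equation}
By the min-max principle, $L\le L'$ implies $\tr e^{-L'}\le\tr e^{-L}$. Hence $R_t(\theta)$ does not increase when $t$ grows or when entries are appended to $\theta$.

We need the inequality of Golden and Thompson \cite{Go,T} in the form
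\begin{equation}\label{GT}
\tr e^{-A(L+L')}\le\tr\big(e^{-L}e^{-L'}\big)^A ,
\end{equation}
for Hermitian matrices $L,L'$ and $A$ a power of $2$. It results from the Lie product formula and their inequality $\tr(UV)^{2A}\le\tr(U^2V^2)^A$ for positive definite $U$ and $V$.

\section{Small eigenvalues and random generators}\label{sec:eig}

In this section $G=S_1\times\dots\times S_m$ is a product of finite simple groups, and we identify $G^k$ with $\prod_j S_j^k$. An irreducible representation of $G$ is called \emph{full} if it is non-trivial on every factor. Let $\ell^2_{\mathrm{full}}(G)$ be the sum of the full subrepresentations of $\ell^2(G)$. Writing $G_J=\prod_{j\in J}S_j$, we have
\begin{equation}\label{dec}
\ell^2(G)=\mathbb{C}\oplus\bigoplus_{J\ne\emptyset}\ell^2_{\mathrm{full}}(G_J).
\end{equation}

For each $j$, let $\varphi_j:S_j\to(0,1]$ be a function such that $|\chi|\le\chi(1)\varphi_j$ for all non-trivial irreducible characters $\chi$ of $S_j$. The choice $\varphi_j\equiv1$ is always possible. If $S_j\in\cS(r)$ and $|S_j|\ge s_0$, then (F2) allows the \emph{standard} choice
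\[
\varphi_j(1)=1,\qquad \varphi_j(g)=|S_j|^{-c_0}\quad\text{for } g\ne 1.
\]
Let $\sigma_j$ be a probability measure on $S_j^k$. For a possibly empty sequence of words $\bw=(w_1,\dots,w_i)$, let $\sigma_j^{\bw}$ be the probability measure proportional to
\[
\varphi_j(w_1(\theta))\cdots\varphi_j(w_i(\theta))\,d\sigma_j(\theta).
\]
For the standard choice we have
\begin{equation}\label{tilt}
\sigma_j^{\bw}\le|S_j|^{i}\,\sigma_j .
\end{equation}

\begin{proposition}\label{eig}
Let $0<a\le1\le T$, let $t=T\log|G|$, and let $p\ge1$ be an integer. Suppose that
\begin{equation}\label{hyp}
\E\prod_{j=1}^m\int\varphi_j(X_t(\theta))\,d\sigma_j^{\bw}(\theta)\le|G|^{-a}
\end{equation}
for every sequence $\bw$ of fewer than $p$ words. Let $\Theta\in G^k$ have law $\prod_j\sigma_j$, and let $g\in G^p$ be uniform and independent of $\Theta$. Then the expected number of eigenvalues of $\Delta_{(\Theta,g)}$ on $\ell^2_{\mathrm{full}}(G)$ that do not exceed
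\[
\delta=a/(32\,Tp^2)
\]
is at most $4|G|^{1-ap/2}$.
\end{proposition}

\begin{proof}
Write $\Theta=(\theta^{(j)})_j$ and $H(\Theta)=\E\prod_j\varphi_j(X_t(\theta^{(j)}))$, the expectation being over the walk only. If $w_1,w_2,\dots$ are independent copies of $X_t$, then
\[
\E\,H(\Theta)^i=\E\prod_j\int\varphi_j(w_1(\theta))\cdots\varphi_j(w_i(\theta))\,d\sigma_j(\theta).
\]
For $i\le p$ we condition on $\bw=(w_1,\dots,w_{i-1})$ and apply (\ref{hyp}). This gives $\E H^i\le|G|^{-a}\,\E H^{i-1}$, and so
\begin{equation}\label{moment}
\E\,H(\Theta)^p\le|G|^{-ap}.
\end{equation}

Fix a full representation $\pi$ of dimension $D$. Its character is a product of non-trivial irreducible characters of the factors, so $\tr e^{-t\Delta_\Theta}\le D\,H(\Theta)$ in $\pi$. Let $P$ be the spectral projection of $\Delta_\Theta$ for the interval $[0,a/(2T)]$. Then
\begin{equation}\label{rank}
D^{-1}\rank P\le|G|^{a/2}H(\Theta).
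\end{equation}
Put $B=P\pi(g_p)\cdots P\pi(g_2)P\pi(g_1)$. By Schur's lemma, the average of $\pi(g_i)^{-1}P\pi(g_i)$ over $g_i$ is the scalar $D^{-1}\rank P$. Averaging over $g_p,\dots,g_1$ in turn, we get
\begin{equation}\label{HS}
\E_g\tr B^*B=D\,(D^{-1}\rank P)^p .
\end{equation}

Let $V$ be the spectral subspace of $\Delta_{(\Theta,g)}$ in $\pi$ for $[0,\delta]$. A unit vector $v\in V$ satisfies
\[
\|Pv-v\|^2\le\frac{2T\delta}{a}=\frac1{16p^2}
\quad\text{and}\quad
\|\pi(g_i)v-v\|^2\le2\delta\le\frac1{16p^2}.
\]
Thus $B$ is a product of $2p$ contractions, each of which moves $v$ by at most $1/(4p)$. It follows that $\|Bv\|\ge1/2$, and hence $\dim V\le4\tr B^*B$. By (\ref{moment})--(\ref{HS}),
\[
\E\dim V\le 4D\,|G|^{-ap/2}.
\]
Since $\pi$ occurs $D$ times in $\ell^2(G)$ and $\sum_\pi D^2\le|G|$, the proposition follows.
\end{proof}

\section{Reduction to an estimate on long words}\label{sec:red}

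For $\alpha\in\mathbb{R}$, let $\cM(k,\alpha)$ be the set of non-negative measures $\sigma$ on $S^k$ of total mass at most $1$ such that $\sigma\le s^\alpha\lambda^k$. For a non-negative measure $\sigma$ on $S^k$, a word $w\in F_k$ and an integer $m\ge1$, we set
\[
Z_\sigma(w)=\sigma\{\theta\mid w(\theta)=1\},\qquad
\|\sigma\|_{m,t}=\big(\E\,Z_\sigma(X_t)^m\big)^{1/m}.
\]
The quantity $\|\sigma\|_{m,t}$ is monotone, homogeneous and subadditive in $\sigma$, and it is at most the total mass. Regarding the product measure $\sigma^m$ as a measure on $(S^m)^k$, we have
\begin{equation}\label{dual}
\|\sigma\|_{m,t}^m=\int R_t(\Theta)\,d\sigma^m(\Theta).
\end{equation}
In particular $\|\sigma\|_{m,t}$ is non-increasing in $t$, and
\begin{equation}\label{marg}
\|\sigma\|_{m,t}\le\|\bar\sigma\|_{m,t}
\end{equation}
whenever $\bar\sigma$ is the marginal of $\sigma$ on a subset of the $k$ entries.

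\begin{theorem}\label{words}
There are a constant $0<c_1\le c_0$ and an integer $C_1$, depending only on $r$, with the following property. For each integer $\alpha\ge1$ there exist $T\ge1$ and $s_1$ such that
\[
\|\sigma\|_{m,t}\le s^{-c_1}
\]
whenever $s\ge s_1$, $\sigma\in\cM(C_1\alpha,\alpha)$, $1\le m\le s^\alpha$ and $t\ge Tm\log s$.
\end{theorem}

\begin{remark}
Take $k=C_1\alpha$, $\sigma=\lambda^k$ and $m=\lfloor t/(T\log s)\rfloor$, where $T\log s\le t\le s^\alpha$. By Markov's inequality, the probability that the word $X_t$ vanishes on more than a proportion $s^{-c_1/2}$ of $S^k$ is at most $e^{-c_1t/(4T)}$. So almost-laws are exponentially rare up to length $|S|^{k/C_1}$.
\end{remark}

\begin{proof}[Deduction of Theorem \ref{main}]
Write $G=\prod_jS_j$. There are at most $|S|^d$ homomorphisms from $G$ to $S$, so each isomorphism type $S$ occurs at most $|S|^d$ times. Sums over $S$ below run over the types that occur. We have
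\begin{equation}\label{zeta}
\sum_S|S|^{-4}\le2\sum_{n\ge s(G)}n^{-4}\le s(G)^{-3}.
\end{equation}
Put $p=\alpha=\lceil8(d+6)/c_1\rceil$ and $k=C_1\alpha$, and take $T$ and $s_1$ from Theorem \ref{words}. We choose $C$, depending only on $r$, so that $Cd\ge k+p$. Let $(\Theta,g)\in G^k\times G^p$ be the first $k+p$ entries of $\theta$. We examine the summands in (\ref{dec}) according to the size of $h=\log|G_J|$, compared with a large constant $h_0=h_0(r,d)\ge32$.

\smallskip
\emph{The case $h\ge h_0$.}
Call a type $S$ occurring in $G_J$ \emph{large} if $|S|^\alpha\ge2h$. If $h_0$ is large enough, every large type satisfies $|S|\ge\max\{s_0,s_1\}$ and $2|S|^{-c_1}\le|S|^{-c_1/2}$. The other types have order less than $y=(2h)^{1/\alpha}$. Since $\alpha\ge2d+4$, their total contribution to $h$ is at most
\[
2y\cdot y^d\cdot\log y\le2(2h)^{1/2}\le h/2 .
\]

We apply Proposition \ref{eig} to $G_J$ with uniform measures $\sigma_j$. We take the standard $\varphi_j$ on the large factors and $\varphi_j\equiv1$ on the others. Fix a sequence $\bw$ of fewer than $p$ words. For a factor of large type $S$, the integral in (\ref{hyp}) depends on $j$ only through $S$, and we denote it by $f_S$. By (\ref{tilt}) the measure $\sigma=\sigma_j^{\bw}$ belongs to $\cM(k,\alpha)$, and $f_S\le Z_\sigma(X_t)+|S|^{-c_0}$. The integer $m=\lceil h/\log|S|\rceil$ satisfies $m\log|S|\le2h\le|S|^\alpha$. So, at time $t=2Th$, Theorem \ref{words} gives
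\[
\|f_S\|_{L^{h/\log|S|}}\le\|f_S\|_{L^m}\le|S|^{-c_1}+|S|^{-c_0}\le|S|^{-c_1/2}.
\]
Let $n_S$ be the multiplicity of $S$ in $G_J$. The numbers $n_S\log|S|/h$ add up to at most $1$, so H\"older's inequality yields
\[
\E\prod_{S\text{ large}}f_S^{\,n_S}\le\prod_{S\text{ large}}|S|^{-c_1n_S/2}\le|G_J|^{-c_1/4}.
\]
This is (\ref{hyp}), with $a=c_1/4$ and with $2T$ in place of $T$. Hence there is $\delta=\delta(r,d)>0$ such that $\Delta_\theta\ge\Delta_{(\Theta,g)}\ge\delta$ on $\ell^2_{\mathrm{full}}(G_J)$, except with probability at most
\[
4|G_J|^{1-c_1p/8}\le|G_J|^{-d-4}.
\]
The sum of these bounds over all non-empty $J$ is
\[
\prod_j\big(1+|S_j|^{-d-4}\big)-1\le\exp\Big(\sum_S|S|^{-4}\Big)-1\le2s(G)^{-3}.
\]

\smallskip
\emph{The case $h<h_0$.}
Here it suffices that $\theta$ generate $G$. Indeed, a unit vector in $\ell^2_{\mathrm{full}}(G_J)$ is moved a distance at least $1$ by some element of $G_J$. That element is a word of length at most $|G_J|$ in the generators, so $\Delta_\theta\ge e^{-2h_0}/2$ on this space.

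By \cite{H}, the tuple $\theta$ generates $G$ provided that its projection to each factor generates that factor and no isomorphism between two factors carries one projection to the other. By (F1), and by two-generation for the finitely many $S$ with $|S|<s_0$, a random pair fails to generate $S$ with probability at most $|S|^{-c}$ for some $c=c(r)>0$. Also $|\mathrm{Aut}\,S|\le|S|^2$. After enlarging $C$ in terms of $r$, the probability that $\theta$ does not generate $G$ is therefore at most
\[
\sum_S\big(|S|^{d-c\lfloor Cd/2\rfloor}+|S|^{2d+2-Cd}\big)\le2\sum_S|S|^{-4}\le2s(G)^{-3}.
\]

\smallskip
Combining the two cases, we obtain $\gap(\theta)\ge\min\{\delta,e^{-2h_0}/2\}/(Cd)$ with probability at least $1-4s(G)^{-3}\ge1-s(G)^{-2}$.
\end{proof}

\begin{proof}[Deduction of Corollary \ref{cor}]
The group $G$ has finitely many factors of each order, and every irreducible representation of $G$ factors through a finite subproduct. Along an exhaustion by finite subproducts, the events in Theorem \ref{main} decrease to the event $\gap(\theta)\ge\varepsilon$. This proves the first claim. For the second, apply the first to the product of the factors of order at least $N$, and let $N\to\infty$.
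\end{proof}

\section{An algebraic property of words with constants}\label{sec:alg}

In this section $s$ is assumed large in terms of $r$, and we regard $S$ as a subgroup of $\mathrm{PGL}_n(K)$ by (F3). We first find a curve of small degree that carries many points of $S$.

Take an element of $S$ whose order $Q\ge s^{c_0}$ is prime to the characteristic. In a suitable basis it is represented by $\diag(\zeta^{a_1},\dots,\zeta^{a_n})$, where $\zeta$ is a primitive $Q$-th root of unity and $a_1=0$. The multiples of $(a_1,\dots,a_n)$ modulo $Q$ give $Q$ distinct points of $[0,Q)^n$. Divide this cube into $(\lceil Q^{1/n}\rceil-1)^n<Q$ equal cubes. Two of the points lie in the same cube, and their difference is an integer vector $e\ne0$ with $e_1=0$ and $|e_i|\le2Q^{1-1/n}$. We set
\[
\tau(z)=\diag(z^{e_1},\dots,z^{e_n}).
\]
Then $\tau(z)\in S$ for every $z$ in the group $\mu_Q\subset K$ of $Q$-th roots of unity.

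\begin{definition}
For $y=(y_1,\dots,y_{2A})\in S^{2A}$, put
\[
Y(z)=\prod_{i=1}^A\big(y_{2i-1}\,\tau(z)\,y_{2i}\,\tau(z)^{-1}\big).
\]
We call $y$ \emph{degenerate} if $Y(z)$ is the identity of $\mathrm{PGL}_n(K(z))$, with $z$ an indeterminate.
\end{definition}

\begin{lemma}\label{alg}
Let $c_2=2^{-n_0-1}c_0$. The following hold for every $A\ge1$.
\begin{itemize}
\item[(i)] The proportion of degenerate sequences in $S^{2A}$ is at most $s^{-c_2A}$.
\item[(ii)] If $y$ is not degenerate, the proportion of $z\in\mu_Q$ with $Y(z)=1$ is at most $8As^{-c_2}$.
\end{itemize}
\end{lemma}

The proof uses the next statement, which we verify afterwards.

\begin{sublemma}\label{sub}
Let $v\in\bP^{n-1}(K)$ and let $V\subset K^n$ be a proper subspace. The proportion of $g\in S$ with $gv\in\bP(V)$ is at most $2s^{-4c_2}$.
\end{sublemma}

\begin{proof}[Proof of Lemma \ref{alg}]
For (ii), represent the $y_i$ by matrices. The entries of $Y(z)$ are Laurent polynomials with exponents of modulus at most $4AQ^{1-1/n}$. As $Y(z)$ is not scalar, some off-diagonal entry or some difference of diagonal entries is a non-zero Laurent polynomial. It has at most $8AQ^{1-1/n}$ zeros in $\mu_Q$, and $Q^{-1/n}\le s^{-c_2}$.

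For (i) we adapt the averaging argument of Powers \cite{P}. The group $\mathrm{PGL}_n(K(z))$ acts unitarily on $\ell^2(\mathcal{X})$, where $\mathcal{X}=\bP^{n-1}(K(z))$ carries the counting measure. Let $\Pi$ be the average of the operators in $S$, which is an orthogonal projection, and write $\tau$ for the operator of $\tau(z)$. For uniform $y$ and any $x\in\mathcal{X}$,
\[
\Prob(y\text{ is degenerate})\le\Prob(Y(z)x=x)
=\langle(\Pi\tau\Pi\tau^{-1})^A\delta_x,\delta_x\rangle\le\|\Pi\tau\Pi\|^A .
\]
Evaluation at $z=0$, after normalizing the homogeneous coordinates, is an $S$-equivariant map $\rho:\mathcal{X}\to\bP^{n-1}(K)$. Let $V_-$ be spanned by the basis vectors for which $e_i$ is minimal, and let $V_+$ be spanned by the others. Both subspaces are proper, and
\[
\rho(x)\notin\bP(V_+)\quad\text{implies}\quad\rho(\tau x)\in\bP(V_-).
\]
So, if $E_\pm$ denotes multiplication by the indicator function of $\rho^{-1}(\bP(V_\pm))$, we have
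\[
\tau=\tau E_++E_-\tau(1-E_+).
\]
By Sublemma \ref{sub}, each of the sets $\rho^{-1}(\bP(V_\pm))$ contains at most a proportion $2s^{-4c_2}$ of any $S$-orbit. Hence $\|E_\pm\Pi\|^2\le2s^{-4c_2}$, and
\[
\|\Pi\tau\Pi\|\le\|E_+\Pi\|+\|\Pi E_-\|\le3s^{-2c_2}\le s^{-c_2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Sublemma \ref{sub}]
Let $\nu$ be the uniform probability measure on the orbit of $v$. Let $b_i$ be the largest value of $\nu(\bP(V))$ over subspaces $V$ of dimension $i$, so that $b_0=0$. Take $1\le i<n$ and a subspace $V$ attaining $b_i$. Its stabilizer in $S$ is a proper subgroup. If $g$ and $g'$ are independent and uniform in $S$, then $gV=g'V$ with probability at most $s^{-c_0}$, by (\ref{index}). The invariance of $\nu$ and the Schwarz inequality give
\[
b_i^2\le\E\,\nu\big(\bP(gV\cap g'V)\big)\le b_{i-1}+s^{-c_0}.
\]
By induction $b_i\le2s^{-c_0/2^i}$. This is at most $2s^{-4c_2}$, because $i\le n_0-1$.
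\end{proof}

\section{The induction in the proof of Theorem \ref{words}}\label{sec:ind}

\subsection{Choice of constants}
We fix the constants
\[
\kappa=c_2/8,\qquad p_*=\lceil8/\kappa\rceil,\qquad \ell=p_*+1,\qquad i_*=\lceil p_*/\kappa\rceil ,
\]
all of which depend only on $r$.

\begin{definition}
Let $k\ge0$, $i\ge-1$ and $j\ge0$ be integers. We say that $\mathrm{P}(k,i,j)$ holds if there are constants $B$, $T\ge1$ and $s_1$, depending only on $r,k,i,j$, such that
\[
\|\sigma\|_{m,t}\le Bs^{-\kappa}
\]
whenever $s\ge s_1$, $\sigma\in\cM(k,i\kappa)$, $1\le m\le s^{j\kappa}$ and $t\ge Tm\log s$.
\end{definition}

For $k=0$ we understand that $S^0$ is a point and $F_0$ is the trivial group. The statement $\mathrm{P}(k,-1,j)$ always holds, since the measures concerned have mass at most $s^{-\kappa}$. The next proposition says that $\ell$ uniform letters both improve the exponent and extend the range of $m$. It is proved in Section \ref{sec:step}.

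\begin{proposition}\label{step}
Let $i\ge0$, and suppose that either $j=0$, or $j\ge1$ and $\mathrm{P}(k,i+i_*,j-1)$ holds. Then there are $T'$ and $s_1'$, depending only on $r,k,i,j$, such that
\[
\|\sigma\times\lambda^\ell\|_{m,t}\le12\,s^{-2\kappa}
\]
whenever $s\ge s_1'$, $\sigma\in\cM(k,i\kappa)$, $1\le m\le s^{j\kappa}$ and $t\ge T'm\log s$.
\end{proposition}

\subsection{The diffuse and concentrated parts of a measure}

\begin{lemma}\label{split}
If $\mathrm{P}(k,i-1,j)$ holds together with the hypotheses of Proposition \ref{step}, then $\mathrm{P}(k+\ell,i,j)$ holds.
\end{lemma}

\begin{proof}
Regard $\sigma\in\cM(k+\ell,i\kappa)$ as a measure on $S^k\times S^\ell$. Its marginal $\bar\sigma$ on $S^k$ belongs to $\cM(k,i\kappa)$. Let the diffuse part $\sigma_1$ be the restriction of $\sigma$ to the points $(\theta,y)$ with
\[
\sigma(\theta,y)\le s^{\kappa-\ell}\,\bar\sigma(\theta),
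\]
and let $\sigma_2=\sigma-\sigma_1$ be the concentrated part. Then $\sigma_1\le s^\kappa\,\bar\sigma\times\lambda^\ell$. At a point in the support of $\sigma_2$ we have
\[
\bar\sigma(\theta)<s^{\ell-\kappa}\sigma(\theta,y)\le s^{(i-1)\kappa-k},
\]
so the marginal $\bar\sigma_2$ belongs to $\cM(k,(i-1)\kappa)$. By subadditivity and (\ref{marg}),
\[
\|\sigma\|_{m,t}\le s^\kappa\|\bar\sigma\times\lambda^\ell\|_{m,t}+\|\bar\sigma_2\|_{m,t}\le(12+B)s^{-\kappa}
\]
for large $s$, $m\le s^{j\kappa}$ and $t\ge\max\{T,T'\}\,m\log s$. Here $B$ and $T$ come from $\mathrm{P}(k,i-1,j)$.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{words}]
Put $N(i,j)=i+1+j(i_*+1)$. We claim that $\mathrm{P}(k,i,j)$ holds for all $k\ge\ell N(i,j)$, and argue by induction on $N(i,j)$. The case $i=-1$ is trivial. For $i\ge0$ we have
\[
N(i-1,j)=N(i+i_*,j-1)=N(i,j)-1,
\]
so Lemma \ref{split} applies with $k-\ell$ in place of $k$. This proves the claim.

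Now take $i=j=\lceil\alpha/\kappa\rceil$. Then $\ell N(i,j)\le C_1\alpha$ for an integer $C_1$ depending only on $r$. The theorem follows with $c_1=\kappa/2$, the constant $B$ being absorbed for large $s$.
\end{proof}

\section{The estimate for the diffuse part}\label{sec:step}

It remains to prove Proposition \ref{step}. If $j=0$, then $m=1$, and we pass to the marginal on two of the uniform entries. By (\ref{dual}), (\ref{marg}) and (F1),
\[
\|\sigma\times\lambda^\ell\|_{1,t}\le s^{-c_0}+s^{-1}+e^{-2c_0t}\le3s^{-2\kappa}\quad\text{for } t\ge\log s .
\]

From now on we suppose that $j\ge1$ and that $s$ is large in terms of $r,k,i,j$. The constants $B$ and $T$ are those of $\mathrm{P}(k,i+i_*,j-1)$. Adding a multiple of $\lambda^k$ to $\sigma$, we may assume that $\sigma$ is a probability measure in $\cM(k,i\kappa+1)$. We put
\[
k'=k+p_*,\qquad \sigma'=\sigma\times\lambda^{p_*},
\]
so that $\sigma\times\lambda^\ell=\sigma'\times\lambda$. Given $m\le s^{j\kappa}$, let
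\[
m_0=\min\{m,\lfloor s^{(j-1)\kappa}\rfloor\},
\]
and let $A\ge1$ be the least power of $2$ with $Am_0\ge m$. Then
\begin{equation}\label{A}
m\le Am_0\le2m,\qquad A\le4s^\kappa .
\end{equation}

\subsection{Equidistribution on $m_0$ factors}

\begin{lemma}\label{flat}
Let $\delta=\kappa/(64\,Tp_*^2)$ and $t_0=\delta^{-1}m_0\log s$. The set
\[
\cB=\{\Theta\in(S^{m_0})^{k'}\mid R_{t_0}(\Theta)>s^{-m_0+2\kappa m_0}\}
\]
satisfies $(\sigma')^{m_0}(\cB)\le4\cdot2^{m_0}s^{-2\kappa m_0}$.
\end{lemma}

\begin{proof}
Let $J\subset\{1,\dots,m_0\}$ be non-empty. We apply Proposition \ref{eig} to $S^J$ with $p=p_*$, using the measure $\sigma$ and the standard function $\varphi$ on every factor. By (\ref{tilt}), the measures $\sigma^{\bw}$ that occur belong to $\cM(k,(i+i_*)\kappa)$. For $t=T|J|\log s$, Minkowski's inequality bounds the left side of (\ref{hyp}) by
\[
\big(\|\sigma^{\bw}\|_{|J|,t}+s^{-c_0}\big)^{|J|}\le\big(Bs^{-\kappa}+s^{-c_0}\big)^{|J|}\le s^{-\kappa|J|/2}.
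\]
So (\ref{hyp}) holds with $a=\kappa/2$, and $1-ap_*/2\le-1$.

Let $\Theta$ have law $(\sigma')^{m_0}$, and let $N_\Theta$ be the number of eigenvalues of $\Delta_\Theta$ on $\ell^2(S^{m_0})$ that do not exceed $\delta$. Summing over $J$ in (\ref{dec}), we obtain
\[
\E N_\Theta\le1+4\sum_{J\ne\emptyset}s^{-|J|}\le4\cdot2^{m_0}-3 .
\]
On the other hand
\[
s^{m_0}R_{t_0}(\Theta)=\tr e^{-t_0\Delta_\Theta}\le N_\Theta+s^{m_0}e^{-\delta t_0}=N_\Theta+1 .
\]
The lemma follows from Markov's inequality.
\end{proof}

\subsection{A word in which one letter is rare}
Let $x$ be the last letter of $F_{k'+1}$. Let $u_1,\dots,u_{2A}$ be independent copies of the walk $X_{t_0}$ on the first $k'$ letters, and define the random word
\[
W=\prod_{l=1}^A\big(u_{2l-1}\,x\,u_{2l}\,x^{-1}\big).
\]

\begin{lemma}\label{compare}
For $t\ge6k'At_0$ we have $\|\sigma'\times\lambda\|_{m,t}^m\le\E\,Z_{\sigma'\times\lambda}(W)^m$.
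\end{lemma}

\begin{proof}
Let $G=S^m$ and $(\Theta,b)\in G^{k'}\times G$. In the regular representation $\pi$, put $L=\Delta_\Theta$ and $L'=\pi(b)L\pi(b)^{-1}$. For each entry $\Theta_l$ of $\Theta$,
\[
\|\pi(b\Theta_lb^{-1})v-v\|^2\le6\|\pi(b)v-v\|^2+3\|\pi(\Theta_l)v-v\|^2 .
\]
Hence $L+L'\le6k'\Delta_{(\Theta,b)}$. By (\ref{GT}),
\begin{align*}
R_t(\Theta,b)&\le|G|^{-1}\tr e^{-At_0(L+L')}\\
&\le|G|^{-1}\tr\big(e^{-t_0L}e^{-t_0L'}\big)^A=\Prob\big(W(\Theta,b)=1\big).
\end{align*}
We integrate this with respect to $(\sigma'\times\lambda)^m$ and use (\ref{dual}).
\end{proof}

\subsection{The zero set of the word $W$}

\begin{lemma}\label{zero}
With probability at least $1-s^{-2\kappa m}$ we have $Z_{\sigma'\times\lambda}(W)\le11s^{-2\kappa}$.
\end{lemma}

\begin{proof}
If $g\in S$ and $z\in\mu_Q$ are independent and uniform, then $g\tau(z)$ is uniform in $S$, and we use it as the value of the letter $x$. For $\theta\in S^{k'}$ define $y=y(u,\theta,g)\in S^{2A}$ by
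\[
y_{2l-1}=g^{-1}u_{2l-1}(\theta)g,\qquad y_{2l}=u_{2l}(\theta).
\]
Then $W(\theta,g\tau(z))=gY(z)g^{-1}$, with $Y$ as in Section \ref{sec:alg}. Let $D_u$ be the set of pairs $(\theta,g)$ for which $y$ is degenerate, and let $\xi_u=(\sigma'\times\lambda)(D_u)$. By Lemma \ref{alg}(ii) and (\ref{A}),
\begin{equation}\label{Z}
Z_{\sigma'\times\lambda}(W)\le\xi_u+8As^{-8\kappa}\le\xi_u+s^{-2\kappa}.
\end{equation}

We estimate $\xi_u^{m_0}$, which is the measure of $D_u^{m_0}\subset(S^{m_0})^{k'}\times S^{m_0}$. Let $\eta_u$ be the measure of the set of $(\Theta,\mathbf{g})\in D_u^{m_0}$ with $\Theta\notin\cB$. Lemma \ref{flat} gives
\begin{equation}\label{xi}
\xi_u^{m_0}\le4\cdot2^{m_0}s^{-2\kappa m_0}+\eta_u .
\end{equation}
Fix $\Theta\notin\cB$ and $\mathbf{g}\in S^{m_0}$. The elements $u_1(\Theta),\dots,u_{2A}(\Theta)$ of $S^{m_0}$ are independent. By (\ref{sup}), the law of each is at most $s^{2\kappa m_0}$ times the uniform law, and conjugation by $\mathbf{g}$ preserves this bound. Under the uniform law the $m_0$ coordinates are independent, so Lemma \ref{alg}(i) yields
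\[
\Prob\big((\Theta,\mathbf{g})\in D_u^{m_0}\big)\le s^{4\kappa Am_0}\cdot s^{-8\kappa Am_0}=s^{-4\kappa Am_0}.
\]
Therefore $\E\,\eta_u\le s^{-4\kappa Am_0}$. By Markov's inequality and (\ref{A}),
\[
\Prob\big(\eta_u>s^{-2\kappa m_0}\big)\le s^{-2\kappa Am_0}\le s^{-2\kappa m}.
\]
Outside this event, (\ref{xi}) gives $\xi_u\le10s^{-2\kappa}$, and (\ref{Z}) gives the required bound.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{step}]
Put $T'=12k'/\delta$. If $t\ge T'm\log s$, then $t\ge6k'At_0$ by (\ref{A}). Since $Z_{\sigma'\times\lambda}\le1$, Lemmas \ref{compare} and \ref{zero} give
\[
\|\sigma\times\lambda^\ell\|_{m,t}^m\le s^{-2\kappa m}+(11s^{-2\kappa})^m\le(12s^{-2\kappa})^m .
\]
This proves the proposition, and with it Theorems \ref{words} and \ref{main}.
\end{proof}

\end{document}
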